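# Energy decay for Lions–Feireisl weak solutions of the compressible Navier–Stokes equations in the whole space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite-energy weak solutions of the isentropic Navier–Stokes equations in $\mathbb R^d$, $d=2,3$, with positive density at infinity and $\gamma>d/2$. The data may be arbitrarily large, and the density may vanish or be unbounded. We prove that the energy of every such solution, averaged over unit time intervals, tends to zero. Under a relaxed strong energy inequality, which we show can be met for every initial datum, we prove a compressible analogue of Wiegner's theorem: the energy decays at the rate of the linearized flow, up to the sharp threshold $t^{-d/2-1}$. For integrable data we find the asymptotic profile and the exact limit of $t^{d/2}E(t)$.

## 1. Introduction

### 1.1 The problem

Let $d\in\{2,3\}$, $\gamma>d/2$, $\mu>0$ and $2\mu+d\lambda\ge0$. Put $\nu=2\mu+\lambda$. We study
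$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\frac{\rho^\gamma}{\gamma}=Lu
\tag{1.1}
$$
in $\mathbb R^d$, where $Lu=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u$ and $(\rho,u)\to(1,0)$ at infinity. Any pressure $A\rho^\gamma$ and any positive far-field density reduce to this case by scaling.

Write $m=\rho u$ and
$$
H(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)},\qquad 
E(t)=\int\Big(\frac{|m|^2}{2\rho}+H(\rho)\Big)dx,
$$
$$
\mathcal D(u,v)=\int\big(\mu\nabla u:\nabla v+(\mu+\lambda)\operatorname{div}u\operatorname{div}v\big)dx,\qquad D(t)=\mathcal D(u,u).
$$
Where $\rho=0$, the quotient $|m|^2/\rho$ is $0$ if $m=0$ and $+\infty$ otherwise. Initial data are pairs $(\rho_0,m_0)$ with $\rho_0\ge0$ and finite energy $E_0$.

**Definition.** A *weak solution* is a pair $(\rho,u)$ with the following properties.

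1. $0\le\rho\in C([0,\infty);L^1_{loc})$, $u\in L^2_{loc}([0,\infty);H^1_{loc})$, $m\in C_w([0,\infty);L^1_{loc})$, and $(\rho,m)(0)=(\rho_0,m_0)$.
2. System (1.1) holds in distributions. So does
$$\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)=(\beta(\rho)-\rho\beta'(\rho))\operatorname{div}u\tag{1.2}$$
for every $\beta\in C^1[0,\infty)$ that is constant for large arguments.
3. $E(t)+\int_0^tD\le E_0$ for all $t\ge0$.

It is *admissible* if, for some $K\ge0$,
$$
E(t)+\int_s^tD\le E(s)+Ke^{-s}\qquad\text{for a.e. }s>0\text{ and all }t\ge s.\tag{1.3}
$$

By convexity, $E$ is lower semicontinuous in $t$. It therefore makes no difference whether these inequalities are required for all $t$ or for almost all $t$. The case $K=0$ of (1.3) is the usual strong energy inequality.

The Lions–Feireisl theory gives the following result, which we use only in Proposition 3.

**Theorem A.** *Every initial datum of finite energy has a weak solution.*

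See [1, 2] and, for unbounded domains with positive density at infinity, [3, Chapter 7]. References [2, 3] are written for $d=3$; the construction in the plane is the same.

Leray asked whether the energy of his weak solutions of the incompressible equations tends to zero. Kato [4] and Masuda [5] answered this question. Schonbek [6] and Wiegner [7] found the decay rates, and Skalák [8] proved a converse to Wiegner's theorem. We address the same questions for (1.1).

### 1.2 Best previously known results

*Whole space, small solutions.* Optimal rates for small smooth solutions go back to Matsumura and Nishida [9], and asymptotic profiles to Hoff and Zumbrun [10]. Recent refinements [11, 12] still require smallness in a critical or stronger norm. Hu and Wu [13] treat discontinuous solutions with small energy and bounded density.

*Whole space, large regular solutions.* He, Huang and Wang [14] obtain the optimal $L^p$–$L^2$ rates in $\mathbb R^3$. They assume that the solution is global and smooth, that $\inf\rho_0>0$, that $\sup_t\|\rho(t)\|_{C^\alpha}<\infty$, and that $\mu>\lambda/2$. See also [15]. Lei and Song [16] prove convergence to equilibrium for large strong solutions of a planar heat-conducting model whose bulk viscosity grows with the density.

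*Lions–Feireisl solutions.* Qualitative stabilization was proved by compactness in [17, 18]. In bounded domains, exponential decay is due to Fang, Zi and Zhang [19] for bounded density and to Peng, Shi and Wu [20] in general. Potential forces are treated in [21, 22]. These proofs of decay rates rest on the Poincaré inequality and the Bogovskii operator. As noted in [14], that method does not apply in the whole space.

To my knowledge, for large weak solutions in $\mathbb R^d$ with positive far-field density, neither a rate nor convergence of the energy to zero was known.

### 1.3 New results

**Theorem 1.** *Every weak solution satisfies $\int_t^{t+1}E(s)\,ds\to0$ as $t\to\infty$. Every admissible weak solution satisfies $E(t)\to0$.*

To state the rates, set
$$
a=\rho-1,\qquad h=\operatorname{sgn}(a)\sqrt{2H(\rho)},\qquad U=(a,m),\qquad \Psi=(h,m/\sqrt\rho),
$$
so that $E=\frac12\|\Psi\|_2^2$. Let $P_r$ be the Fourier projection onto $\{|\xi|\le r\}$. Put $k_0=\min(1,1/\nu)$ and $P=P_{k_0}$. Let $V=(\sigma,v)$ solve the linearized system
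$$
\partial_t\sigma+\operatorname{div}v=0,\qquad \partial_tv+\nabla\sigma=Lv,\qquad V(0)=PU_0.\tag{1.4}
$$
The projection is needed because $U_0=(\rho_0-1,m_0)$ belongs in general only to $L^2+L^1$.

**Theorem 2.** *Let $(\rho,u)$ be any admissible weak solution.*

**(i) Rates.** *For $0<\alpha\le d/2+1$,*
$$E(t)=O(t^{-\alpha})\iff\|V(t)\|_2^2=O(t^{-\alpha}).$$
*In particular, if $U_0\in L^p$ with $1\le p<2$, then $E(t)=O(t^{-d(1/p-1/2)})$.*

**(ii) Profile.** *If $U_0\in L^1$, then*
$$
\|\Psi(t)-V(t)\|_2=\begin{cases}O(t^{-5/4}),&d=3,\\ O(t^{-1}\log t),&d=2.\end{cases}
$$
*Moreover, with $\bar a=\int(\rho_0-1)\,dx$ and $\bar m=\int m_0\,dx$,*
$$
\lim_{t\to\infty}t^{d/2}E(t)=\frac12\left[\frac{\bar a^2+|\bar m|^2/d}{(4\pi\nu)^{d/2}}+\frac{(1-1/d)|\bar m|^2}{(8\pi\mu)^{d/2}}\right].\tag{1.5}
$$

**(iii) Sharpness of the threshold.** *If $E_0>0$ and $\|V(t)\|_2^2=o(t^{-d/2-1})$, then there are $c,C>0$ such that $c\le t^{d/2+1}E(t)\le C$ for all large $t$.*

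On unbounded domains the strong energy inequality is delicate. Dell'Oro and Feireisl [23] obtain it when the total mass is finite, which is not our situation. This is why (1.3) allows an error term.

**Proposition 3.** *For every initial datum of finite energy and every $K>0$, there is a weak solution satisfying (1.3).*

Thus every finite-energy datum has a global solution to which both theorems apply. I do not claim that every weak solution is admissible.

### 1.4 Method

The starting point is the treatment of the FENE model by Luo and Yin [24]. There, one unknown has no spatial diffusion. They combine its dissipation with the fluid energy using a large parameter. They then run Schonbek's Fourier splitting, estimating the extra stress by the time-integrated dissipation.

Here the unknown without diffusion is the density, and the energy inequality gives it no dissipation. We create one by testing the momentum equation with $\nabla(1-\Delta)^{-1}b$, where $b$ is a bounded monotone truncation of the pressure.

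Test functions built from renormalized densities come from [1, 2], and their use in Lyapunov functionals from [19, 20]. The untruncated corrector $\int\rho u\cdot\nabla(1-\Delta)^{-1}(\rho-1)$, with a symmetrization of the Bessel kernel, is used for strong solutions in [16]. Low-frequency estimates in the variables $(a,m)$ appear in [14].

The main new estimate is Proposition 5. It shows that every error term is controlled by the dissipation, with no smallness assumption and no pointwise bound on $\rho$.

## 2. Preliminaries

In Sections 2–4, constants implicit in $\lesssim$ and $\approx$ depend only on $d,\gamma,\mu,\lambda,E_0$. In particular $E\lesssim1$. Estimates involving $u$ hold for almost every time.

Define
$$
q=\frac{\rho^\gamma-1}{\gamma}=a+(\gamma-1)H,\qquad \Pi=\rho u\otimes u+(\gamma-1)H\,\mathrm{Id}.
$$
Taylor's formula and the behaviour at infinity give
$$
\begin{aligned}
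&|a|\approx|q|\approx|h|,\quad |h-a|+|h-q|\lesssim a^2&&\text{on }\{\rho\le2\},\\
&H\approx q\approx\rho^\gamma&&\text{on }\{\rho>2\}.
\end{aligned}\tag{2.1}
$$
Also $(\sqrt\rho-1)^2\lesssim H$ everywhere, and $a^2/\rho\lesssim H$ on $\{\rho\ge1/2\}$. Hence, pointwise,
$$
|U-\Psi|+|\Pi|\lesssim|\Psi|^2,\qquad |au|\lesssim|\Psi|^2+|u|^2.\tag{2.2}
$$

By (2.1), the set $\{|a|>1/2\}$ has measure at most $CE_0$. Tile $\mathbb R^d$ by cubes of volume $2CE_0+1$. Then $\rho\ge1/2$ on at least half of each cube $\mathcal C$, so Poincaré's inequality gives
$$\int_{\mathcal C}|u|^2\lesssim\int_{\mathcal C}(|\nabla u|^2+\rho|u|^2).$$
Summing over the cubes and using (2.2), we obtain
$$
\|u\|_{H^1}^2+\|au\|_1\lesssim E+D,\qquad \|U-\Psi\|_1+\|\Pi\|_1\lesssim E.\tag{2.3}
$$
In particular,
$$\|PU\|_2^2\lesssim E+E^2\lesssim E.\tag{2.4}$$

We fix exponents for Sections 2–4. Let $\kappa=\min(\gamma,2)$. If $d=3$, let $p=6$. If $d=2$, choose $p\in[4,\infty)$ with $1/\kappa+2/p<1$. Define $\theta$ and $\ell$ by
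$$
\frac1\kappa+\frac2p+\frac1\theta=1,\qquad \frac1\ell=\frac1p+\frac1\theta .
$$
Since $\gamma>d/2$, we have $2<\theta<\infty$ and $2<\ell<p$. Thus $H^1\subset L^\ell\cap L^p$. Moreover,
$$
\|u\|_p\lesssim1+D^{1/2},\qquad \|u\|_4^2+\|u\|_p^2\lesssim D^{1/2}+D.\tag{2.5}
$$
For $D\ge1$ this follows from (2.3) and Sobolev's inequality. For $D\le1$ we have $\|u\|_2\lesssim1$, and the Gagliardo–Nirenberg inequality gives $\|u\|_j^2\lesssim D^{d(1/2-1/j)}\le D^{1/2}$ for $j=4,p$.

Since $u=m-au$, system (1.1) can be written as
$$
\partial_ta+\operatorname{div}m=0,\qquad \partial_tm+\nabla a-Lm=f:=-\operatorname{div}\Pi-L(au).\tag{2.6}
$$
Finally, $L^1\subset H^{-2}$ because $d\le3$. So (1.1) and (2.3) imply $U\in H^1(0,T;H^{-3})$ for every $T$. By weak continuity, $U(t)$ agrees at every time with the continuous representative. We may therefore pair $U$ with any function in $H^1(0,T;H^3)$ and use the product rule in time.

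## 3. A dissipation for the density

Fix $\chi\in C^1(\mathbb R)$ with $0\le\chi'\le1$, such that $\chi(z)=z$ for $z\le q(2)$ and $\chi$ is constant for large $z$. Put $b=b(\rho)=\chi(q(\rho))$. Then
$$b=q\ \text{ on }\{\rho\le2\},\qquad \|b\|_\infty\lesssim1,\qquad \|b\|_2^2\lesssim E.$$

Let $G$ be the kernel of $(1-\Delta)^{-1}$. It is positive, radially decreasing and has integral one, and $\nabla G\in L^1$. Set
$$
B=\nabla(1-\Delta)^{-1},\qquad \phi=Bb,\qquad N=-\int q\operatorname{div}\phi\,dx=\int q\,(b-G*b)\,dx.
$$
The operator $B$ maps $L^2$ to $H^1$ and is bounded on $L^\infty$. By Mikhlin's theorem, $\nabla B$ and $B\operatorname{div}$ are bounded on $L^j$ for $1<j<\infty$.

**Lemma 4.** *We have $0\le N\lesssim E$ and*
$$
\|\phi\|_{H^1}^2=(2\pi)^{-d}\int\frac{|\xi|^2}{1+|\xi|^2}|\hat b|^2d\xi\le N,\tag{3.1}
$$
$$
\int_{\{\rho>2\}}\rho^\gamma dx+\|b\|_4^4\lesssim N.\tag{3.2}
$$

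*Proof.* By (2.1), $\|q1_{\rho\le2}\|_2^2+\|q1_{\rho>2}\|_1\lesssim E$. Together with the bounds on $b$, this gives $|N|\lesssim E$. It also justifies the symmetrization
$$
N=\frac12\iint G(x-y)\,\big(q(x)-q(y)\big)\big(b(x)-b(y)\big)\,dx\,dy.\tag{3.3}
$$
Since $0\le\chi'\le1$, the product of the two differences is at least $|b(x)-b(y)|^2$. Thus $N\ge\int b(b-G*b)$, which is (3.1) by Plancherel's theorem.

If $\rho(x)>2$ and $\rho(y)\le3/2$, the same product is $\gtrsim\rho(x)^\gamma$. The set $\{\rho>3/2\}$ has measure at most $CE_0$. Let $\mathcal B$ be the ball of volume $CE_0+1$ centred at the origin. For every $x$,
$$
\int_{\{\rho(y)\le3/2\}}G(x-y)\,dy\ge\inf_{\mathcal B}G>0 .
$$
So (3.3) gives the first bound in (3.2).

For the second bound, write $b=G*b-\operatorname{div}\phi$. We have
$$\|\operatorname{div}\phi\|_4^4\le4\|b\|_\infty^2\|\operatorname{div}\phi\|_2^2\lesssim N.$$
Since $\nabla G*b=\phi$, the Gagliardo–Nirenberg inequality gives
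$$\|G*b\|_4^4\lesssim\|b\|_2^{4-d}\|\phi\|_2^d\lesssim N^{d/2}\lesssim N.\qquad\square$$

Put $Q=N^{1/2}(D^{1/2}+D)$. Because $N\lesssim1$, for every $\varepsilon>0$ we have
$$Q\le\varepsilon N+C_\varepsilon D.\tag{3.4}$$
Lemma 4 and (2.5) give
$$
\|\rho1_{\rho>2}\|_\kappa\lesssim N^{1/\kappa}\lesssim N^{1/2},\qquad \|bu\|_2^2\le\|b\|_4^2\|u\|_4^2\lesssim Q.\tag{3.5}
$$

**Proposition 5.** *Every weak solution satisfies, for $0\le s<t$,*
$$
\int_s^tN\lesssim E(s)+E(t)+\int_s^tD.\tag{3.6}
$$

*Proof.* By (1.2),
$$\partial_tb=-\operatorname{div}(bu)+g\operatorname{div}u,$$
where $g=b-\rho b'(\rho)$ is bounded. Hence
$$
\|(1-\Delta)^{-1}\partial_tb\|_2+\|\partial_t\phi\|_2\lesssim Q^{1/2}+D^{1/2},\tag{3.7}
$$
$$
\|\partial_t\phi\|_\ell\lesssim\|b\|_\theta\|u\|_p+\|B(g\operatorname{div}u)\|_{H^1}\lesssim\|u\|_p+D^{1/2}.\tag{3.8}
$$

Let $\eta_\delta$ be a standard mollifier in $x$, and put $\phi_\delta=\eta_\delta*\phi$. By (3.7), $\phi_\delta\in H^1(0,T;H^3)$. So $I_\delta=\int m\cdot\phi_\delta$ is absolutely continuous, and
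$$
I_\delta'-\int q\operatorname{div}\phi_\delta=\int m\cdot\partial_t\phi_\delta+\int\rho u\otimes u:\nabla\phi_\delta-\mathcal D(u,\phi_\delta).\tag{3.9}
$$
Mollification does not increase Lebesgue norms, so all the following bounds are uniform in $\delta$.

*The corrector.* By (2.3),
$$|I_\delta|\le\|\Psi\|_2\|\phi\|_2+\|U-\Psi\|_1\|\phi\|_\infty\lesssim E.$$

*The viscous term.* By (3.1), $|\mathcal D(u,\phi_\delta)|\lesssim D^{1/2}N^{1/2}\le Q$.

*The convective term.* Split the integral at $\rho=2$ and use $\|\nabla\phi\|_\theta\lesssim\|b\|_\theta\lesssim1$. By (2.5), (3.1) and (3.5),
$$
\Big|\int\rho u\otimes u:\nabla\phi_\delta\Big|\lesssim\|u\|_4^2\|\nabla\phi\|_2+\|\rho1_{\rho>2}\|_\kappa\|u\|_p^2\|\nabla\phi\|_\theta\lesssim Q.
$$

*The time derivative.* Write $m=u+a1_{\rho\le2}u+a1_{\rho>2}u$. For the first part, integrate by parts and use (3.7):
$$
\Big|\int u\cdot\partial_t\phi_\delta\Big|\le\|\operatorname{div}u\|_2\|(1-\Delta)^{-1}\partial_tb\|_2\lesssim Q+D.
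$$
For the second part, $|a|\lesssim|b|$ on $\{\rho\le2\}$, so
$$
\int_{\{\rho\le2\}}|au||\partial_t\phi_\delta|\lesssim\|bu\|_2\|\partial_t\phi\|_2\lesssim Q+D.
$$
For the third part, use $1/\kappa+1/p+1/\ell=1$ together with (3.5), (3.8) and (2.5):
$$
\int_{\{\rho>2\}}|au||\partial_t\phi_\delta|\lesssim N^{1/2}\|u\|_p\big(\|u\|_p+D^{1/2}\big)\lesssim Q.
$$

Now integrate (3.9) over $(s,t)$ and let $\delta\to0$. At each time, $\operatorname{div}\phi_\delta\to\operatorname{div}\phi$ in $L^2$ and boundedly almost everywhere. Since $q$ is bounded in $L^2+L^1$, the quantity $-\int q\operatorname{div}\phi_\delta$ converges boundedly to $N$. Therefore
$$\int_s^tN\le C(E(s)+E(t))+C\int_s^t(Q+D).$$
Taking $\varepsilon$ small in (3.4) proves (3.6). $\square$

From now on write $F=D+N$. Proposition 5 and the energy inequality give
$$\int_0^\infty F\,dt\lesssim1.\tag{3.10}$$

## 4. Fourier splitting

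### 4.1 High frequencies

**Lemma 6.** *We have $\|\Psi-(b,u)\|_2^2\lesssim F$. For $0<r\le1$,*
$$
\|\Psi-P_rU\|_2^2\lesssim r^{-2}F+r^dE^2.\tag{4.1}
$$

*Proof.* On $\{\rho\le2\}$ we have $|h-b|\lesssim b^2$ and $|\sqrt\rho-1|\lesssim|b|$. On $\{\rho>2\}$ we have $|h-b|^2\lesssim\rho^\gamma$ and $(\sqrt\rho-1)^2\le\rho$. By Lemma 4, (2.5), (3.4) and (3.5),
$$
\|\Psi-(b,u)\|_2^2\lesssim N+\|bu\|_2^2+\|\rho1_{\rho>2}\|_\kappa\|u\|_p^2\,|\{\rho>2\}|^{1/\theta}\lesssim N+Q\lesssim F.
$$
By (3.1) and Plancherel's theorem, $\|(1-P_r)(b,u)\|_2^2\lesssim r^{-2}F$. Hence $\|(1-P_r)\Psi\|_2^2\lesssim r^{-2}F$. Finally,
$$\|P_r(\Psi-U)\|_2^2\lesssim r^d\|\Psi-U\|_1^2\lesssim r^dE^2.\qquad\square$$

### 4.2 The linear flow

In Fourier variables, (1.4) reads $\partial_t\hat V+\mathcal A(\xi)\hat V=0$, where
$$
\mathcal A(\xi)=\begin{pmatrix}0&i\xi^T\\ i\xi&\mu|\xi|^2\mathrm{Id}+(\mu+\lambda)\xi\xi^T\end{pmatrix}.
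$$
The Hermitian part of $\mathcal A$ lies between $0$ and $\nu|\xi|^2$. So, for $t\ge0$,
$$|e^{-t\mathcal A}|\le1,\qquad |e^{t\mathcal A}|\le e^{\nu|\xi|^2t}.\tag{4.2}$$

Let $k=|\xi|\in(0,k_0]$. The component of $\hat v$ orthogonal to $\xi$ is multiplied by $e^{-\mu k^2t}$. The remaining components $y=\hat\sigma$ and $z=i\xi\cdot\hat v/k$ satisfy $y'=-kz$ and $z'=ky-\nu k^2z$. Direct differentiation shows that
$$
w=|y|^2+|z|^2-\nu k\operatorname{Re}(y\bar z)\quad\text{satisfies}\quad w'=-\nu k^2w.
$$
The last term of $w$ is at most $\frac{\nu k}2(|y|^2+|z|^2)$ in absolute value, and $\nu k\le1$. It follows that, uniformly in $t$,
$$
|\hat V(t,\xi)|^2=e^{-2\mu k^2t}|\hat m_0^\perp|^2+(1+O(k))\,e^{-\nu k^2t}\big(|\hat a_0|^2+|\hat m_0^\parallel|^2\big),\tag{4.3}
$$
where $\parallel$ and $\perp$ refer to the direction of $\xi$. Since $\nu\ge\mu$, it also follows that
$$|e^{-t\mathcal A(\xi)}|\le2e^{-\mu|\xi|^2t/2}\qquad(|\xi|\le k_0).\tag{4.4}$$
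In particular, $\|V(t)\|_2$ is nonincreasing and tends to zero.

### 4.3 Low frequencies

Duhamel's formula for (2.6) gives, for $|\xi|\le k_0$,
$$
(\hat U-\hat V)(t,\xi)=\int_0^te^{-(t-s)\mathcal A(\xi)}(0,\hat f(s,\xi))\,ds.\tag{4.5}
$$
By (2.3), $|\hat f|\lesssim|\xi|(E+D)$ in this range. With (4.4) we obtain, for $r\le k_0$,
$$
\|P_r(U-V)(t)\|_2\lesssim\int_0^t\min\{r,(t-s)^{-1/2}\}^{\frac{d+2}2}(E+D)(s)\,ds.\tag{4.6}
$$

Put
$$J(t)=1+\int_0^tE(s)\,ds.$$
Since $\int_0^\infty D\le E_0$, the right side of (4.6) is $\lesssim r^{(d+2)/2}J(t)$.

Because $E\le E_0$, there is $r_0\in(0,k_0]$ such that for $r\le r_0$ the term $r^dE^2$ in (4.1) can be absorbed into $E$. Thus, for almost every $t$ and all $r\le r_0$,
$$
E(t)\lesssim r^{-2}F(t)+\|P_rU(t)\|_2^2\lesssim r^{-2}F(t)+\|V(t)\|_2^2+r^{d+2}J(t)^2.\tag{4.7}
$$

## 5. Proof of Theorem 1

By (3.10), there are times $t_n\to\infty$, outside any prescribed null set, with $t_nF(t_n)\to0$. Fix $\delta\in(0,1)$ and take $r^2=\delta/t_n$ in (4.7). Since $J(t)\lesssim1+t$ and $r^{d+2}\le r^4$, we get $\limsup_n E(t_n)\lesssim\delta^2$. As $\delta$ is arbitrary,
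$$E(t_n)\to0.\tag{5.1}$$
For an admissible solution, (1.3) with $s=t_n$ now gives $E(t)\to0$.

For a general weak solution, we use the energy identity for the low frequencies. By (2.6),
$$
\frac12\frac d{dt}\|PU\|_2^2+\mathcal D(Pm,Pm)=\int\Pi:\nabla Pm-\int au\cdot LPm .
$$
By (2.2),
$$|\Pi|+|au|\lesssim b^2+|u|^2+|\Psi-(b,u)|^2.$$
By (3.2) and (2.5), the first two terms have $L^2$ norm $\lesssim F^{1/2}+F$. By Lemma 6, the last has $L^1$ norm $\lesssim F$. Bernstein's inequality therefore bounds the right side of the identity by $C(F^{1/2}+F)\|\nabla Pm\|_2$.

Since $\|\nabla Pm\|_2\lesssim1$ by (2.4), Young's inequality gives $\frac d{dt}\|PU\|_2^2\lesssim F$. Hence
$$\sup_{t\ge t_n}\|PU(t)\|_2^2\lesssim E(t_n)+\int_{t_n}^\infty F\longrightarrow0.$$
The first inequality in (4.7), with $r=r_0$, gives $E\lesssim F+\|PU\|_2^2$. Integrating over $(t,t+1)$ completes the proof. $\square$

## 6. Proof of Theorem 2

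In this section the solution is admissible. Constants may depend on it, but not on time. Define the bounded nonincreasing function
$$\mathcal E(T)=\sup_{t\ge T}E(t)+Ke^{-T}.$$
By (1.3) and Proposition 5,
$$\int_T^\infty F\lesssim\mathcal E(T).\tag{6.1}$$
So for each $T>0$ we can choose a time $\tau\in(T/2,T)$ such that
$$F(\tau)\lesssim T^{-1}\mathcal E(T/2),\tag{6.2}$$
and such that (4.1) and (4.7) hold at $\tau$ and (1.3) holds with $s=\tau$.

We also record a consequence of (4.6) with $r=k_0$. Split the integral at $t/2$, and use (6.1) and $(d+2)/4\ge1$. This gives
$$
\|PU(t)-V(t)\|_2\lesssim t^{-(d+2)/4}J(t)+\mathcal E(t/2)\log t\qquad(t\ge2).\tag{6.3}
$$

### 6.1 Proof of (i)

Apply (4.7) at time $\tau$ with $r^2=\Lambda/T$, where $T\ge\Lambda/r_0^2$. Since $\mathcal E(T)\le E(\tau)+2Ke^{-T/2}$ and $J\ge1$,
$$
\mathcal E(T)\le\frac{C_1}\Lambda\mathcal E(T/2)+C\|V(T/2)\|_2^2+C_\Lambda T^{-d/2-1}J(T)^2,
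$$
with $C_1$ independent of $\Lambda$. Fix $\Lambda=16C_1$.

Assume $\|V(t)\|_2^2=O(t^{-\alpha})$. Let $0<\beta\le\alpha$ and put
$$X(S)=\sup_{0\le t\le S}t^\beta\mathcal E(t)<\infty.$$
Since $2^\beta\le8$, there is $T_0\ge1$ such that
$$
T^\beta\mathcal E(T)\le\tfrac12X(S)+C+CT^{\beta-d/2-1}J(T)^2\qquad(T_0\le T\le S).\tag{6.4}
$$
We apply this inequality at most three times.

*Step 1: $\beta=\min(\alpha,3/4)$.* For $1\le T\le S$ we have $J(T)\le(1+4X(S))T^{1-\beta}$. As $d\ge2$, the last term in (6.4) is at most
$$C\,\frac{J(T)}T\,(1+4X(S)).$$
By Theorem 1, $J(T)/T\to0$. Choose $T_1\ge T_0$, independent of $S$, such that $CJ(T)/T\le1/16$ for $T\ge T_1$. Then
$$X(S)\le X(T_1)+\tfrac34X(S)+C.$$
So $X$ is bounded, that is, $\mathcal E(t)=O(t^{-\beta})$.

*Step 2: $\alpha>3/4$ and $\beta=\min(\alpha,3/2)$.* Step 1 gives $J(T)=O(T^{1/4})$. So the last term in (6.4) is bounded, and hence $X$ is bounded.

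*Step 3: $\alpha>3/2$ and $\beta=\alpha$.* Step 2 shows that $J$ is bounded. Since $\alpha\le d/2+1$, the last term in (6.4) is again bounded, and so is $X$.

In all cases $E(t)=O(t^{-\alpha})$.

Conversely, assume $E(t)=O(t^{-\alpha})$. Then $J$ is bounded if $\alpha>1$, and $J(t)=O(t^{1-\alpha}\log t)$ if $\alpha\le1$. In both cases (6.3) gives $\|PU-V\|_2=O(t^{-\alpha/2})$. By (2.4), $\|V\|_2=O(t^{-\alpha/2})$.

Finally, let $U_0\in L^p$ with $1\le p<2$. Then (4.4) and the inequalities of Hölder and Hausdorff–Young give $\|V(t)\|_2^2\lesssim t^{-d(1/p-1/2)}$. $\square$

### 6.2 Proof of (ii)

By (i), $\mathcal E(t)\lesssim t^{-d/2}$. Since $\hat U_0$ is bounded, (4.4) gives
$$
\|\nabla^jV\|_2\lesssim t^{-d/4-j/2},\qquad\|\nabla^jV\|_\infty\lesssim t^{-d/2-j/2}\qquad(j=0,1,2).\tag{6.5}
$$
Put $Z=\frac12\|\Psi-V\|_2^2$. Let $\omega(T)=T^{-5/2}$ if $d=3$, and $\omega(T)=T^{-2}\log^2T$ if $d=2$. We must show that $Z(T)\lesssim\omega(T)$.

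Let $T\ge4$ and take $\tau$ as in (6.2). By (4.1) with $r=k_0$, and by (6.3),
$$
Z(\tau)\lesssim F(\tau)+E(\tau)^2+\|PU(\tau)-V(\tau)\|_2^2\lesssim\omega(T).\tag{6.6}
$$

To carry this bound from $\tau$ to $T$, introduce
$$Y=E-\int U\cdot V+\tfrac12\|V\|_2^2.$$
On $[\tau,T]$,
$$|Y-Z|\le\|U-\Psi\|_1\|V\|_\infty\lesssim T^{-d}.\tag{6.7}$$
Equations (1.1) and (1.4) give
$$
\frac d{dt}\int U\cdot V=\int\Pi:\nabla v+\int au\cdot Lv-2\mathcal D(u,v),\qquad \frac12\frac d{dt}\|V\|_2^2=-\mathcal D(v,v).
$$
Combine these identities with (1.3), and discard $\mathcal D(u-v,u-v)\ge0$. For $\tau\le t\le T$ this yields
$$
Y(t)\le Y(\tau)+Ke^{-\tau}-\int_\tau^t\!\!\int\Pi:\nabla v-\int_\tau^t\!\!\int au\cdot Lv.\tag{6.8}
$$
By (2.3), (6.1) and (6.5), the last integral is bounded in absolute value by
$$CT^{-d/2-1}\int_{T/2}^T(E+D)\lesssim T^{-d}.$$

The tensor $\Pi$ is a quadratic function of $\Psi$. Let
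$$\Pi_V=v\otimes v+\frac{\gamma-1}2\sigma^2\,\mathrm{Id}$$
be the same function of $V$, and put $Z_*=\sup_{[\tau,T]}Z<\infty$. Then $\|\Pi-\Pi_V\|_1\lesssim T^{-d/4}Z_*^{1/2}$ on $[\tau,T]$. Hence
$$
\Big|\int_\tau^t\!\!\int(\Pi-\Pi_V):\nabla v\Big|\lesssim T^{1/2-3d/4}Z_*^{1/2}.\tag{6.9}
$$

The remaining term is a time derivative up to a small error. Indeed,
$$
\int\Pi_V:\nabla v=-\frac12\int|v|^2\operatorname{div}v+\frac{\gamma-1}2\int\sigma^2\operatorname{div}v,
$$
and (1.4) gives
$$
\int\sigma^2\operatorname{div}v=-\frac13\frac d{dt}\int\sigma^3,
$$
$$
\int|v|^2\operatorname{div}v=-\frac d{dt}\int\sigma|v|^2+\int\sigma^2\operatorname{div}v+2\int\sigma v\cdot Lv.
$$
By (6.5), $\int|V|^3\lesssim T^{-d}$ and $|\int\sigma v\cdot Lv|\lesssim T^{-d-1}$ on $[\tau,T]$. Therefore
$$\Big|\int_\tau^t\!\!\int\Pi_V:\nabla v\Big|\lesssim T^{-d}.$$

Inserting these bounds into (6.8), and using (6.6) and (6.7), we find
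$$Z_*\lesssim\omega(T)+T^{-d}+T^{1/2-3d/4}Z_*^{1/2}.$$
Since $T^{1-3d/2}\le T^{-d}\lesssim\omega(T)$, Young's inequality gives $Z_*\lesssim\omega(T)$. This is the profile estimate.

It follows that $E(t)=\frac12\|V(t)\|_2^2+o(t^{-d/2})$. The function $\hat U_0$ is bounded and continuous, with $\hat U_0(0)=(\bar a,\bar m)$. Integrate (4.3), substitute $\xi=\eta/\sqrt t$, and apply dominated convergence. The spherical mean of $|\bar m^\parallel|^2$ is $|\bar m|^2/d$, and
$$(2\pi)^{-d}\int e^{-c|\eta|^2}d\eta=(4\pi c)^{-d/2}.$$
This gives (1.5). $\square$

### 6.3 Proof of (iii)

We follow the idea used by Miyakawa and Schonbek [25] for incompressible flow. Here there is no Leray projection, so the trace of the momentum flux survives.

The upper bound follows from (i). In particular $E+D\in L^1(0,\infty)$, so the matrix
$$\Pi_\infty=\int_0^\infty\!\!\int\Pi\,dx\,dt$$
is well defined. Its trace is $\gtrsim\int_0^\infty E$. This is positive because $E_0>0$ and $E$ is lower semicontinuous at $t=0$. Thus $\Pi_\infty\neq0$.

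Let $|\eta|\le1$ and $\xi=\eta/\sqrt t$, with $t\ge k_0^{-2}$. By (4.5),
$$
R(t,\eta):=\sqrt t\,e^{t\mathcal A(\xi)}(\hat U-\hat V)(t,\xi)=\int_0^te^{s\mathcal A(\xi)}\big(0,\sqrt t\,\hat f(s,\xi)\big)\,ds.
$$
By (4.2), the integrand is bounded by $C(E+D)(s)$. For almost every fixed $s$, it converges as $t\to\infty$ to $(0,-i\hat\Pi(s,0)\eta)$. Hence $R(t,\eta)\to(0,-i\Pi_\infty\eta)$.

Again by (4.2), $|R|\le e^\nu\sqrt t\,|\hat U-\hat V|$. Plancherel's theorem and Fatou's lemma give
$$
\liminf_{t\to\infty}t^{d/2+1}\|PU-V\|_2^2\gtrsim\int_{|\eta|\le1}|\Pi_\infty\eta|^2d\eta>0.
$$
Since $\|V\|_2^2=o(t^{-d/2-1})$ and $\|PU\|_2^2\lesssim E$, the lower bound follows. $\square$

By (4.4), part (iii) applies for example to every nonzero compactly supported finite-energy $U_0$ whose moments of order zero and one vanish. For such data $\|V\|_2^2=O(t^{-d/2-2})$. So the range of $\alpha$ in (i) cannot be enlarged.

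## 7. Proof of Proposition 3

We restart the solution whenever it has lost too much energy. Concatenation of weak solutions is a familiar device in semiflow selection; see [26].

Write $\Gamma(t)=E(t)+\int_0^tD$ and set $t_0=0$. Suppose the solution has been constructed up to time $t_j$, with $E(t_j)<\infty$. By Theorem A, continue it to $[t_j,\infty)$ by a weak solution with datum $(\rho,m)(t_j)$. This continuation satisfies $\Gamma(t)\le\Gamma(t_j)$ for $t\ge t_j$. Define
$$
t_{j+1}=\inf\{t\ge t_j:\ \Gamma(t)\le\Gamma(t_j)-Ke^{-t}\}.
$$
If the set is empty, put $t_{j+1}=\infty$ and stop.

Otherwise the set is closed, because $\Gamma$ is lower semicontinuous, and it does not contain $t_j$. Hence $t_{j+1}>t_j$ and
$$\Gamma(t_{j+1})\le\Gamma(t_j)-Ke^{-t_{j+1}}.$$
Keep the solution up to time $t_{j+1}$ and repeat.

Since $\Gamma\ge0$, at most $E_0e^T/K$ restarts occur in $(0,T]$. The construction therefore covers $[0,\infty)$. The functions $\rho$, $\beta(\rho)$ and $m$ are continuous in time, as distributions, across each $t_j$. So (1.1) and (1.2) hold globally. Also $\Gamma\le E_0$, so the result is a weak solution.

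Finally, let $s\in[t_j,t_{j+1})$ and $t\ge s$. By construction,
$$\Gamma(t)\le\Gamma(t_j)<\Gamma(s)+Ke^{-s}.$$
This is (1.3). $\square$

## References

1. P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford University Press, 1998.
2. E. Feireisl, A. Novotný, H. Petzeltová, On the existence of globally defined weak solutions to the Navier–Stokes equations, *J. Math. Fluid Mech.* 3 (2001).
3. A. Novotný, I. Straškraba, *Introduction to the Mathematical Theory of Compressible Flow*, Oxford University Press, 2004.
4. T. Kato, Strong $L^p$-solutions of the Navier–Stokes equation in $\mathbb R^m$, with applications to weak solutions, *Math. Z.* 187 (1984).
5. K. Masuda, Weak solutions of Navier–Stokes equations, *Tôhoku Math. J.* 36 (1984).
6. M. E. Schonbek, $L^2$ decay for weak solutions of the Navier–Stokes equations, *Arch. Rational Mech. Anal.* 88 (1985).
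7. M. Wiegner, Decay results for weak solutions of the Navier–Stokes equations on $\mathbb R^n$, *J. London Math. Soc.* 35 (1987).
8. Z. Skalák, On the characterization of the Navier–Stokes flows with the power-like energy decay, *J. Math. Fluid Mech.* 16 (2014).
9. A. Matsumura, T. Nishida, The initial value problem for the equations of motion of compressible viscous and heat-conductive fluids, *Proc. Japan Acad. Ser. A* 55 (1979).
10. D. Hoff, K. Zumbrun, Multi-dimensional diffusion waves for the Navier–Stokes equations of compressible flow, *Indiana Univ. Math. J.* 44 (1995).
11. Z. Xin, J. Xu, Optimal decay for the compressible Navier–Stokes equations without additional smallness assumptions, arXiv:1812.11714.
12. J. Ni, L. Wang, Z. Zhang, Compressible Navier–Stokes equations with a potential force: global well-posedness and optimal time-decay rates for arbitrarily large $L^2$ initial data, arXiv:2608.00465.
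13. X. Hu, G. Wu, Optimal decay rates of isentropic compressible Navier–Stokes equations with discontinuous initial data, *J. Differential Equations* 269 (2020).
14. L. He, J. Huang, C. Wang, Global stability of large solutions to the 3D compressible Navier–Stokes equations, arXiv:1710.10778.
15. J. Gao, Z. Wei, Z. Yao, The optimal decay rate of strong solution for the compressible Navier–Stokes equations with large initial data, arXiv:1911.04791.
16. Q. Lei, X. Song, Global existence and large-time behavior of strong solutions to the two-dimensional full compressible Navier–Stokes equations with degenerate heat conductivity and large initial data, arXiv:2611.33110.
17. E. Feireisl, H. Petzeltová, Large-time behaviour of solutions to the Navier–Stokes equations of compressible flow, *Arch. Rational Mech. Anal.* 150 (1999).
18. A. Novotný, I. Straškraba, Stabilization of weak solutions to compressible Navier–Stokes equations, *J. Math. Kyoto Univ.* 40 (2000).
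19. D. Fang, R. Zi, T. Zhang, Decay estimates for isentropic compressible Navier–Stokes equations in bounded domain, arXiv:1104.2516.
20. Y. Peng, X. Shi, Y. Wu, Exponential decay for Lions–Feireisl's weak solutions to the barotropic compressible Navier–Stokes equations in 3D bounded domains; preprint version by Peng and Shi, arXiv:1805.06352.
21. L. Kang, Y. Peng, C. Xiong, Nonlinearly exponential stability for Lions–Feireisl's weak solutions to the barotropic compressible Navier–Stokes equations with large potential external forces, arXiv:2506.23807.
22. X. Song, C. Xiong, Uniform exponential stability for finite energy weak solutions to the barotropic compressible Navier–Stokes equations with large potential external forces, arXiv:2610.35320.
23. F. Dell'Oro, E. Feireisl, On the energy inequality for weak solutions to the Navier–Stokes equations of compressible fluids on unbounded domains, *Nonlinear Anal.* 128 (2015).
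24. W. Luo, Z. Yin, The Liouville theorem and the $L^2$ decay of the FENE dumbbell model of polymeric flows, arXiv preprint, March 2016.
25. T. Miyakawa, M. E. Schonbek, On optimal decay rates for weak solutions to the Navier–Stokes equations in $\mathbb R^n$, *Math. Bohem.* 126 (2001).
26. D. Breit, E. Feireisl, M. Hofmanová, Solution semiflow to the isentropic Euler system, *Arch. Rational Mech. Anal.* 235 (2020).
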